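# LLT POLYNOMIALS, THETA FUNCTIONS, TRACES OF THE SHIFT AND POLYHEDRAL PLETHYSM

Claude

*Autonomous unpublished manuscript*

**Abstract.** Place irreducible $GL_n$-modules at finitely many points of the sphere. We give a positive combinatorial rule for decomposing their tensor product under $GL_n\times\Gamma$, where $\Gamma$ is any finite group of rotations preserving the configuration. This covers the dihedral symmetrizations of all tensor powers, the tetrahedral, octahedral and icosahedral symmetrizations, and the plethysm $s_{22}\circ s_\lambda$. The main step is to write $q$-Littlewood–Richardson coefficients as traces of a shift operator in a basis of quantum theta functions.

**Contents.** 1. Introduction. 2. Plethysm and rotation groups. 3. Scattering diagrams. 4. The algebra of tableaux. 5. The trace of the shift. 6. Specialization at roots of unity. 7. The rule. 8. The case of the tetrahedron.

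## 1. Introduction

Our subject is the decomposition of a tensor power $V_\lambda^{\otimes k}$ of an irreducible $GL_n$-module under a group permuting the factors. For the trivial group, the answer is the Littlewood–Richardson rule. For the symmetric group, it is the Schur expansion of the plethysms $s_\mu\circ s_\lambda$, and finding a positive rule is Problem 9 of Stanley [St].

Carré and Leclerc [CL] solved the case $k=2$ with domino tableaux. Lascoux, Leclerc and Thibon [LLT] introduced their $q$-analogues of products of Schur functions in order to treat cyclic groups of any order. They conjectured that reduction modulo $1-q^k$ separates the eigenspaces of a $k$-cycle (see [Ii]), and asked for a correspondingly refined Littlewood–Richardson rule. Blasiak [Bl] found one for $k=3$.

To our knowledge, the published rules that allow arbitrary $\lambda$ and arbitrary constituents are these two and their composites. They concern iterated wreath products of cyclic groups of orders 2 and 3. Other rules restrict the inner shape [MT] or the constituent [PPS]. General plethysm coefficients lie in the quantum counting class #BQP [CHPPW].

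We show that a refined rule exists for *every finite group of rotations of three-dimensional space*, acting on any finite set of points of the sphere. The rule is uniform in $k$ and $\lambda$. Besides the cyclic groups, it covers the dihedral groups of all orders and the rotation groups of the regular polyhedra, including the simple group $A_5$. The tetrahedron gives the Schur expansion of $s_{22}\circ s_\lambda$.

This does not settle Stanley's problem. In degree four we obtain $s_4\circ s_\lambda+s_{1111}\circ s_\lambda$, but not the two summands separately. The objects that we count are recursively defined trees, and are less simple than tableaux.

The proof has three steps. First, LLT polynomials are specializations of products in a quantum torus, which carries a basis of theta functions and a shift operator. We prove that their Schur coefficients are traces of the shift composed with a multiplication. Second, the coefficients of theta functions are sums of easily computed characters of $SU(2)$. Third, from these characters we assemble a representation of the rotation group, and identify it by evaluating the trace formula at roots of unity.

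The theta functions are those of Gross, Hacking, Keel and Kontsevich [GHKK] and of Davison and Mandel [DM], taken for the quiver of Hernandez and Leclerc [HL]. The reduction to rank two follows the perturbation method of [GHKK, DM] and the flow trees of [AB]. The $SU(2)$-module attached to charges placed in space comes from the theory of framed BPS states [GMN]. Traces of cluster automorphisms appear in [CNV], and for rectangular shapes our trace is analogous to the constant term formulas of [DK].

Section 2 states the result. Section 3 develops the required positivity properties of scattering diagrams, and Section 4 relates them to tableaux. The trace formula is proved in Section 5. Section 6 treats roots of unity, Section 7 gives the rule, and Section 8 works out an example.

## 2. Plethysm and rotation groups

Partitions have at most $n$ parts, and symmetric polynomials are in $x_1,\dots,x_n$. We write $\langle f,s_\nu\rangle$ for the coefficient of $s_\nu$ in $f$.

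Let $\Gamma\subset SO(3)$ be a finite group and $Z$ a finite $\Gamma$-stable subset of the unit sphere. Let $z\mapsto\lambda(z)$ be a family of partitions which is constant on orbits. Then $\Gamma$ acts on
$$M_\nu=\mathrm{Hom}_{GL_n}\Big(V_\nu,\ \bigotimes_{z\in Z}V_{\lambda(z)}\Big),$$
with character
$$\mathrm{tr}(g\mid M_\nu)=\Big\langle \prod_{O}p_{|O|}\circ s_{\lambda(O)},\ s_\nu\Big\rangle. \tag{2.1}$$
The product runs over the cycles $O$ of $g$ on $Z$.

As in [PPS], a *positive rule* counts objects that have polynomial size and can be recognized in polynomial time. In other words, it places a function in #P. Here $n$, $|\Gamma|$, $|Z|$ and the partitions are written in unary.

**Theorem 2.1.** *The multiplicity in $M_\nu$ of an irreducible character $\chi$ of $\Gamma$ is given by the positive rule (7.3) below. It belongs to #P as a function of $\Gamma,Z,\lambda,\nu$ and $\chi$.*

**Corollary 2.2.** *For every partition $\lambda$ there are positive rules for:*

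1. *the decomposition of $V_\lambda^{\otimes k}$ under the product of $GL_n$ and the dihedral group of order $2k$, for all $k$;*
2. *the Schur expansions of $s_{22}\circ s_\lambda$ and of $(s_4+s_{1111})\circ s_\lambda$.*

*Proof.* For (1), take a regular $k$-gon on the equator. For (2), take a regular tetrahedron, so that $\Gamma=A_4$. The trivial character of $A_4$ induces $s_4+s_{1111}$, and each nontrivial linear character induces $s_{22}$. ∎

The triangle gives the three plethysms $s_\mu\circ s_\lambda$ with $|\mu|=3$.

## 3. Scattering diagrams

### 3.1. Walls

Let $N$ be a lattice with basis $(a_i)_{i\in I}$ and an integral skew form $\Lambda$. Let $N^+$ be the monoid spanned by the basis, and let $|\gamma|$ be the sum of the coordinates of $\gamma\in N^+$. We use the quantum torus
$$X^\gamma X^\delta=t^{\Lambda(\gamma,\delta)}X^{\gamma+\delta}.$$
Each coefficient considered below involves finitely many vectors of $N^+$. The words "generic" and "near" refer to those vectors, so $I$ may be infinite.

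A *spin character* is the character of a finite-dimensional $SU(2)$-module, that is, a sum of polynomials $[h]_t=(t^h-t^{-h})/(t-t^{-1})$ with $h\ge1$. We regard such modules as superspaces, with parity given by the action of $-1$. The corresponding Adams operations are $w(t)\mapsto w(t_r)$, where $t_r=(-1)^{r-1}t^r$. Set
$$\mathbb E(wX^\gamma)=\exp\sum_{r\ge1}\frac{w(t_r)\,X^{r\gamma}}{r\,(t_r-t_r^{-1})}.$$
If $h=\Lambda(\gamma,p)$, the commutation rule gives
$$\mathbb E(wX^\gamma)\,X^p\,\mathbb E(wX^\gamma)^{-1}=\sum_j c_jX^{p+j\gamma},\qquad
\sum_j c_ju^j=\exp\sum_{r\ge1}\frac{(-1)^{r-1}}{r}\,w(t_r)\,[h]_{t^r}\,u^r. \tag{3.1}$$

For a vector $p$, let $\theta_p=\Lambda(p,\cdot)\in\mathrm{Hom}(N,\mathbb R)$.

**Theorem 3.1** ([KS]; see also [GHKK, DM]). *Given initial data $w_i(t)$, there is a unique family of locally constant functions $\Omega_\gamma$, defined at the generic points of the hyperplanes $\gamma^\perp$ for $0\neq\gamma\in N^+$, with the following properties.*

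*(a) Along a generic path, multiply from right to left the factors $\mathbb E(\Omega_\gamma(\theta)X^\gamma)^{\pm1}$ at the crossing points $\theta$, with sign $+$ when $\theta(\gamma)$ increases. The product depends only on the endpoints.*

*(b) Near $\theta_\gamma$, the function $\Omega_\gamma$ equals $w_i$ if $\gamma=a_i$, and is zero otherwise.*

Let $P$ be a plane containing $\gamma$. If $\Lambda|_P=0$, the factors that meet at a generic point of $P^\perp$ commute, so $\Omega_\gamma$ does not jump there. In particular, $\Omega_\gamma$ is constant near $-\theta_\gamma$. We call this value $\Omega^*_\gamma$.

### 3.2. Two generators

**Lemma 3.2.** *Let $N=\mathbb Za\oplus\mathbb Za'$ with $\Lambda(a,a')=h>0$, and let the initial data $w,w'$ be spin characters. Then every $\Omega^*_{ra+r'a'}$ is a spin character. Its degree is at most $hrr'+r\deg w+r'\deg w'$, and its value at $1$ is at most $2^{hrr'}w(1)^rw'(1)^{r'}$.*

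*Proof.* Condition (a) reads
$$\mathbb E(wX^a)\,\mathbb E(w'X^{a'})=\prod_\gamma\mathbb E(\Omega_\gamma^*X^\gamma), \tag{3.2}$$
with the rays ordered from $a'$ to $a$. Replace $w,w'$ by two alphabets $Y,Y'$, so that $w(t_r)$ becomes $p_r(Y)$. Then
$$\Omega^*_{ra+r'a'}=\sum_{\alpha\vdash r,\ \beta\vdash r'}c_{\alpha\beta}(t)\,s_\alpha(Y)s_\beta(Y').$$
Super Schur functors send $SU(2)$-modules to $SU(2)$-modules. It therefore suffices to study the $c_{\alpha\beta}$.

We use the theorem of Meinhardt and Reineke [MR]. It applies to a quiver with a stability condition such that the skew-symmetrized Euler form vanishes on each slope. It says that the generating series of the semistable stacks of one slope is the plethystic exponential of
$$\frac{1}{t-t^{-1}}\sum_\gamma IC\big(\overline{\mathcal M^{st}_\gamma}\big).$$
This identity holds in the Grothendieck $\lambda$-ring of mixed Hodge modules on the coarse moduli spaces, with $t^2$ the Tate class.

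Take the quiver with two vertices, $h$ arrows from one to the other, and a loop at each vertex. Send a representation to the spectra of its two loops, a point of $\mathrm{Sym}^r\mathbb C\times\mathrm{Sym}^{r'}\mathbb C$. Spectra are additive in extensions, so the Harder–Narasimhan identities hold over this base. Restrict them to the locus where both spectra are simple.

After ordering the eigenvalues, a representation becomes a representation of dimension $(1,\dots,1)$ of the complete bipartite quiver on $r+r'$ vertices, with $h$ arrows for each pair. All classes are then Tate twists of local systems coming from $S_r\times S_{r'}$. The Frobenius characteristic converts convolution into product, and symmetric powers into plethysm.

The one-vertex series become $\mathbb E(t^{-1}YX^a)$ and $\mathbb E(t^{-1}Y'X^{a'})$. Comparing the two chambers of stability gives (3.2) for the alphabets $t^{-1}Y,t^{-1}Y'$. Hence [MR] yields
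$$\Omega^*_{ra+r'a'}(t^{-1}Y,t^{-1}Y')=t^{-r-r'}\sum_j t^{\,j-\dim\mathcal M}\,\mathrm{ch}\,IH^j(\mathcal M).$$
Here $\mathcal M$ is the projective toric moduli space of the bipartite quiver, and the right side is zero if there are no stable points.

Our Adams operations give $s_\alpha(t^{-1}Y)=t^{-r}s_{\alpha'}(Y)$. Thus $c_{\alpha\beta}$ is the centered Poincaré polynomial of the multiplicity space of $(\alpha',\beta')$ in $IH^*(\mathcal M)$. Hard Lefschetz, for an ample class invariant under $S_r\times S_{r'}$, makes it a spin character.

For the bounds, note that $\dim\mathcal M\le hrr'$. A generic change of stability gives a smooth toric resolution whose fixed points are labelled by sets of arrows. Thus $\dim IH^*(\mathcal M)\le2^{hrr'}$. ∎

These polynomials can be computed in polynomial time, by expanding (3.2) up to bidegree $(r,r')$.

### 3.3. Trees

Assume that the $w_i$ are spin characters. For $\theta\in\gamma^\perp$ we define a set $T(\gamma,\theta)$ of *trees*, each with a *value* $w(\tau)$. The set $T(a_i,\theta)$ has one element, of value $w_i$. For $|\gamma|>1$, a tree consists of the following data.

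1. A plane $P\ni\gamma$ with $\Lambda|_P\ne0$, such that $\theta'=\theta+s\theta_\gamma$ vanishes on $P$ for some $s>0$.
2. A set of distinct trees $\tau_j\in T(\gamma_j,\theta')$ with multiplicities $r_j\ge1$, such that the $\gamma_j$ span $P$ and $\sum r_j\gamma_j=\gamma$.
3. A way of assembling the $\tau_j$. Form a new lattice with basis $\tilde a_j$, skew form $\Lambda(\gamma_j,\gamma_l)$ and initial data $w(\tau_j)$. Put $\tilde\gamma=\sum r_j\tilde a_j$.
   - If there are two generators, no further choice is made. The value is $\tilde\Omega^*_{\tilde\gamma}$, computed from (3.2).
   - Otherwise, choose a tree in $\tilde T(\tilde\gamma,\tilde\theta)$ and take its value. Here $\tilde\theta$ is a fixed generic point of $\tilde\gamma^\perp$ near $-\theta_{\tilde\gamma}$.

A generic point near $\theta$ in a rational subspace is always taken to be $\theta+\epsilon v_1+\epsilon^2v_2+\cdots$. The $v_j$ form a fixed rational basis of the subspace, and $\epsilon$ is a positive infinitesimal.

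**Proposition 3.3.** *The values of trees are spin characters, and for generic $\theta\in\gamma^\perp$,*
$$\Omega_\gamma(\theta)=\sum_{\tau\in T(\gamma,\theta)}w(\tau).$$
*Suppose that all $w_i=1$ and $|\Lambda(a_i,a_j)|\le K$. Then trees have size polynomial in $|\gamma|$, $K$ and the size of $\theta$. They can be recognized and evaluated in polynomial time.*

*Proof.* The recursion terminates. Indeed $|\gamma_j|<|\gamma|$, and $|\tilde\gamma|<|\gamma|$ unless all the $\gamma_j$ are basis vectors. In that case there are only two of them, since they span a plane. Lemma 3.2 then gives the first assertion.

Follow the ray $\theta+s\theta_\gamma$. For large $s$, the function $\Omega_\gamma$ has its initial value. It jumps only at the points $\theta'$ of (1), and each such point is generic in $P^\perp$. Since $P^\perp+\mathbb R\theta_\delta=\delta^\perp$ for $0\neq\delta\in P$, the rays issuing from $\theta'$ are again generic. By induction, the trees in $T(\delta,\theta')$ sum to $\Omega_\delta(\theta'+\epsilon\theta_\delta)$.

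Near $\theta'$ the diagram has rank two, and these sums are its initial data. Give each of their trees its own generator, as in (3). Restrict the resulting diagram to the plane of linear forms pulled back from $P$, and push it forward by $\tilde a_j\mapsto\gamma_j$.

At a nonzero point of that plane, the vectors which it annihilates map to a single line, so their factors commute. The pushforward is therefore well defined and satisfies (a). By (b), it has the required initial data. Uniqueness gives
$$\Omega_\gamma(\theta'-\epsilon\theta_\gamma)=\sum_{\tilde\gamma\mapsto\gamma}\tilde\Omega^*_{\tilde\gamma}.$$
The terms whose support maps to a line sum to $\Omega_\gamma(\theta'+\epsilon\theta_\gamma)$. The remaining terms are those described by (2) and (3). Adding the jumps proves the formula.

A tree uses at most $|\gamma|-1$ evaluations of (3.2). This follows by induction from
$$\sum_j(|\gamma_j|-1)+\Big(\sum_jr_j-1\Big)\le|\gamma|-1.$$
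Every node other than a leaf either is such an evaluation or has at least two constituents that are not leaves. The number of nodes is therefore polynomial.

All entries of the skew forms are bounded by $K|\gamma|^2$. By Lemma 3.2 and induction, so are $\deg w(\tau)$ and $\log_2w(\tau)(1)$. Finally, passing from $\theta$ to $\theta'$ divides only by an integer $\Lambda(\gamma,\gamma_j)$. The points therefore also have polynomial size. ∎

### 3.4. Theta functions

From now on all $w_i=1$, and exponents may lie in a larger lattice on which the pairing with $N$ is defined. Attach a series $f=\sum_{\gamma\in N^+}f_\gamma X^{p+\gamma}$ to the *positive chamber*, where all $\theta(a_i)>0$. Conjugating by the products in (a) transports it to a series $f^\theta$ at every generic point $\theta$.

Let $[f:p]$ be the coefficient of $X^p$ in $f^\theta$ for $\theta$ near $\theta_p$. This is well defined by (3.1), since a wall through $\theta_p$ has $\Lambda(\gamma,p)=0$. The matrix $[X^m:p]$ is unitriangular. Hence there are unique series $\vartheta_m$ with $[\vartheta_m:p]=\delta_{mp}$, and
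$$f=\sum_p\,[f:p]\,\vartheta_p.$$
These are the theta functions of [DM], and at $t=1$ those of [GHKK].

Adjoin a generator $a_0$ with $w_0=1$ and $\theta_{a_0}=\theta_p$. Extend $\theta$ by requiring $\theta(a_0+\gamma)=0$. The part of (a) that is linear in $X^{a_0}$ says that
$$\sum_\gamma\Omega_{a_0+\gamma}(\theta)X^{p+\gamma}$$
is transported by conjugation. By (b), this series is $\vartheta_p^\theta$. Proposition 3.3 therefore gives
$$\vartheta_p^\theta=\sum_\tau w(\tau)\,X^{p(\tau)}, \tag{3.3}$$
where $\tau$ runs over the trees for the vectors $a_0+\gamma$, and $p(\tau)=p+\gamma$. We call these the *trees of $\vartheta_p^\theta$*. In particular, all structure constants of the theta functions lie in $\mathbb N[t^{\pm1}]$.

Put
$$C(\gamma)=t^{-\sum_{j<l}\Lambda(p^j,p^l)}\,\big[\vartheta_{p^1}\cdots\vartheta_{p^r}:p^1+\cdots+p^r+\gamma\big].$$

**Lemma 3.4** (locality). *The polynomial $C(\gamma)$ depends only on $\gamma$ and on the restrictions of the $\theta_{p^j}$ to the support of $\gamma$. It vanishes if $\gamma\ne0$ and at most one of these restrictions is nonzero. If $\gamma_1,\gamma_2$ have disjoint, $\Lambda$-orthogonal supports, then $C(\gamma_1+\gamma_2)=C(\gamma_1)C(\gamma_2)$. The first and last assertions also hold for the coefficient of $X^{p+\gamma}$ in $\vartheta_p^\theta$, at a fixed $\theta$.*

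*Proof.* Only generators in the support enter the computation. If $\theta_p$ vanishes on them, then $\vartheta_p$ reduces to the monomial $X^p$, which commutes with every wall. The second assertion follows from $[\vartheta_m:m+\gamma]=0$.

For two orthogonal sets of generators, the two diagrams commute. Their superposition satisfies (a) and (b). The series obtained by multiplying the two sets of coefficients then satisfies the defining property of $\vartheta_p$. Substituting in the definition of $C$ gives multiplicativity. ∎

## 4. The algebra of tableaux

Take a lattice with basis $e_{i,c}$, where $1\le i\le n$ and $c\in\mathbb Z$. The vector $e_{i,c}$ represents an entry $i$ on the diagonal of content $c$. A semistandard tableau $T$ determines the sum $m_T$ of the vectors of its entries. Define
$$\beta(p,p')=\sum_c\sum_{i>j}\big(p_{i,c}\,p'_{j,c}+p_{j,c+1}\,p'_{i,c}\big),\qquad
\Lambda(p,p')=\beta(p,p')-\beta(p',p).$$
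Let $\sigma e_{i,c}=e_{i,c+1}$, and put $\mathrm{wt}(p)_i=\sum_cp_{i,c}$.

The generators of our diagram are $a_{i,c}=e_{i+1,c}-e_{i,c}$, for $i<n$. Set $u_{i,c}(p)=p_{i,c}-p_{i+1,c-1}$, with $p_{n+1,c}=0$. Direct calculation gives
$$\beta(\sigma p',p)=\beta(p,p'),\qquad
\theta_p(a_{i,c})=u_{i,c+1}(p)-u_{i,c}(p). \tag{4.1}$$
The diagram and its theta functions are equivariant under $\sigma$. We call $p$ *dominant* if all $u_{i,c}(p)\ge0$.

Set
$$S_\lambda=\sum_{T\text{ of shape }\lambda}X^{m_T},\qquad
\mathrm{ev}(X^p)=t^{\beta(p,p)}x^{\mathrm{wt}(p)}.$$
The relative order of two entries on equal or adjacent diagonals is determined by their cells. Hence $\beta(m_T,m_T)$ is a number $e(\lambda)$ depending only on the shape, and $\mathrm{ev}(S_\lambda)=t^{e(\lambda)}s_\lambda$. Moreover,
$$\mathrm{ev}(X^pX^{p'})=t^{2\beta(p,p')}\,\mathrm{ev}(X^p)\,\mathrm{ev}(X^{p'}). \tag{4.2}$$

The form $\beta$ counts the inversions of [HHLRU]. Thus $\mathrm{ev}(S_{\lambda^1}\cdots S_{\lambda^k})$ is, up to a power of $t$, the cospin polynomial of [LLT] at $q=t^2$. By (4.1) and (4.2),
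$$\mathrm{ev}(fg)=\mathrm{ev}(\sigma(g)f).$$
We call any linear map with this property a *twisted trace*.

Let $m_\lambda$ be the vector of the tableau whose $i$-th row consists of $i$'s. It is dominant.

**Proposition 4.1.** $S_\lambda=\vartheta_{m_\lambda}$.

*Proof.* At $t=1$, put $X^{e_{i,c}}=Y_{i,2c+i-1}Y_{i-1,2c+i}^{-1}$ in the usual notation of $q$-characters. Then $X^{a_{i,c}}=A^{-1}_{i,2c+i}$. These are the $\hat y$-variables of the initial seed of [HL], and (4.1) gives the exponents of a monomial in that seed. The boundary of the half-infinite quiver of [HL] may be taken far from the coefficient under consideration.

Columns of height $n$ contribute a monomial with $\theta_p=0$, and may be removed. The polynomial $S_\lambda$ is then the $q$-character of an evaluation module [FM]. This module is a minimal affinization, and hence a prime snake module. Prime snake modules are cluster variables of the Hernandez–Leclerc algebra [DLL], and cluster variables are theta functions [GHKK].

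This proves the assertion at $t=1$. The vectors $m_T$ are distinct, and a spin character whose value at $1$ is $1$ equals $1$. The assertion for general $t$ follows from (3.3). ∎

**Lemma 4.2.** *The $\vartheta_m$ with $m$ dominant and finitely supported are Laurent polynomials. They span an algebra $\mathcal A$ over $\mathbb Z[t^{\pm1}]$.*

*Proof.* Every such $m$ is a sum of shifts of the vectors $m_{(1^r)}$. Hence $\vartheta_m$ occurs in the corresponding product of shifted $S_{(1^r)}$. By positivity, it is a finite sum of monomials with nonnegative exponents. The same is then true of every constituent $\vartheta_p$ of a product of these functions. It remains to show that $\vartheta_p$ is infinite if $u_{i,c}(p)<0$ for some $c$ and some $i<n$.

Suppose that $X^{p'}$ occurs in $\vartheta_p$, that $p'-p$ does not involve $a=a_{i,c}$, and that $h=\Lambda(a,p')>0$. Cross the facet $a^\perp$ of the positive chamber, whose only factor is $\mathbb E(X^a)$. On the other side, $X^{p'}$ still occurs and all coefficients are nonnegative. Crossing back, (3.1) shows that $X^{p'+ha}$ occurs in $\vartheta_p$.

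Start with $p'=p$, and let $c+1$ be the first position at which $u_{i,c+1}(p')<0$. Then $h=u_{i,c}(p')-u_{i,c+1}(p')>0$, and
$$u_{i,c}(p'+ha)=u_{i,c+1}(p')<0.$$
The first negative position has moved one step to the left. The argument repeats indefinitely, using a new generator each time. ∎

**Lemma 4.3.** *The map $\mathrm{ev}$ identifies the quotient of $\mathcal A$ by the span of the elements $fg-\sigma(g)f$ with the symmetric polynomials over $\mathbb Z[t^{\pm1}]$.*

*Proof.* Work modulo theta functions of lower weight, and up to powers of $t$. Then $\vartheta_m$ is a product of shifted columns, which can be taken in any order. In the quotient, any one factor can be shifted independently of the others. Thus $\vartheta_m$ is equivalent to $\vartheta_{m_\lambda}=S_\lambda$, where $\lambda=\mathrm{wt}(m)$.

Induction on the dominance order of partitions shows that the $S_\lambda$ span the quotient. Their images $t^{e(\lambda)}s_\lambda$ form a basis. ∎

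## 5. The trace of the shift

For partitions $\mu,\nu$, let $B_{\mu\nu}$ be the set of dominant arrays $b=(b_{i,c})$ such that
$$b_{i,c}=\mu_i\quad(c\ll0),\qquad b_{i,c}=\nu_i\quad(c\gg0).$$
Such an array can be paired with any finitely supported vector. Thus $\vartheta_b$ is defined, and can be multiplied on either side by elements of $\mathcal A$.

These products involve only $\vartheta_{b'}$ with $b'\in B_{\mu\nu}$. Indeed, by locality, each coefficient can be computed after replacing $b$ by a finitely supported dominant vector that agrees with it on a large interval. Lemma 4.2 then applies.

For $f,g\in\mathcal A$, define
$$\xi_{\mu\nu}(f,g)=\sum_{b\in B_{\mu\nu}}\big[f\,\vartheta_{\sigma b}\,g:b\big]. \tag{5.1}$$

**Theorem 5.1.** *For $g\in\mathcal A$,*
$$\xi_{\emptyset\nu}(S_\mu,g)=t^{-e(\mu)}\big\langle s_\mu\,\mathrm{ev}(g),\ s_\nu\big\rangle.$$

For $\mu=\emptyset$, this expresses every Schur coefficient of an LLT polynomial indexed by a tuple of partitions as a trace. We first prove two lemmas.

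**Lemma 5.2.** *The sum (5.1) is finite, and is a twisted trace in $g$. For sufficiently large $L$,*
$$\xi_{\mu\nu}\big(f,\ g\,\sigma^L(g')\big)=\sum_\eta\xi_{\mu\eta}(f,g)\,\xi_{\eta\nu}(1,g'). \tag{5.2}$$

*Proof.* Suppose that $f$ and $g$ are products of theta functions, whose indices sum to $m$ and are supported in $c_0\le c\le c_1$. A contributing array satisfies
$$b-\sigma b=m+\gamma,\qquad\gamma\in N^+.$$
It is determined by $\gamma$, and the weights determine $|\gamma|$.

Split $\gamma$ into *blocks*, supported on maximal intervals of consecutive values of $c$. Distinct blocks are $\Lambda$-orthogonal. By Lemma 3.4, a block disjoint from $[c_0-1,c_1+1]$ makes the term zero. Thus
$$\gamma\text{ is supported in }[c_0-|\gamma|,\ c_1+|\gamma|]. \tag{5.3}$$
This proves finiteness.

In (5.2), the same argument separates $\gamma$ into two distant parts. Between them, $b$ is constant in $c$, and equal to a partition $\eta$. Multiplicativity in Lemma 3.4 gives the formula.

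Finally, take $f,g,g'$ to be theta functions. Both $\xi_{\mu\nu}(f,gg')$ and $\xi_{\mu\nu}(f,\sigma(g')g)$ are rearrangements of the sum of nonnegative terms
$$\sum_{b,b'}\big[f\vartheta_{\sigma b}\,g:b'\big]\,\big[\vartheta_{b'}\,g':b\big].\qquad∎$$

**Lemma 5.3.** *Set $t=1$, and omit the condition that $b$ be dominant in the definition of $\xi_{\mu\nu}(1,g)$. The resulting sum is the coefficient of $x^{\nu-\mu}$ in $\mathrm{ev}(g)$.*

*Proof.* We prove this for every monomial $g=X^m$. Write
$$\vartheta_p=\sum_\gamma s(p,\gamma)X^{p+\gamma},\qquad
X^p=\sum_\gamma s'(p,\gamma)\vartheta_{p+\gamma}.$$
Both $s$ and $s'$ are local and multiplicative as in Lemma 3.4. They depend on $p$ only through $\theta_p$. The sum in question is
$$\sum_{\gamma}\ \sum_{\gamma_1+\gamma_2=\gamma}s(\sigma b,\gamma_1)\,s'(b-\gamma_2,\gamma_2),
\qquad b-\sigma b=m+\gamma, \tag{5.4}$$
where $\mathrm{wt}(\gamma)=\nu-\mu-\mathrm{wt}(m)$. As before, the inner sum vanishes if a block of $\gamma$ is far from the support of $m$.

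By (4.1), $\theta_b(a_{i,c})=u_{i,c+1}(b-\sigma b)$. Using this formula as a definition, (5.4) also makes sense when $c$ ranges over $\mathbb Z/L$. For large $L$, locality shows that its value is unchanged. On this cycle there are finitely many pairs $(\gamma_1,\gamma_2)$, so we may regroup them.

Put $p=b-\gamma_2$ and $\gamma_1=\sigma\gamma_3$. Then
$$s(\sigma b,\gamma_1)=s(p+\gamma_2,\gamma_3),\qquad
p-\sigma p=m+\sigma(\gamma_2+\gamma_3).$$
Thus $\theta_p$ depends only on $\delta=\gamma_2+\gamma_3$, and (5.4) becomes
$$\sum_\delta\ \sum_{\gamma_2+\gamma_3=\delta}s'(p,\gamma_2)\,s(p+\gamma_2,\gamma_3).$$
The matrices $s$ and $s'$ are inverse to one another. Only $\delta=0$ contributes, and it contributes $1$. It is allowed exactly when $\mathrm{wt}(m)=\nu-\mu$. ∎

*Proof of Theorem 5.1.* First set $t=1$. By positivity and Lemma 5.3, $\xi_{\mu\nu}(1,S_{(1)})$ is at most $1$. It is zero unless $\nu/\mu$ is a single box.

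Take a product $g$ of $|\nu|$ widely spaced shifts of $S_{(1)}$. By (5.2), $\xi_{\emptyset\nu}(1,g)\le f^\nu$, where $f^\nu$ is the number of standard tableaux of shape $\nu$. Since $\mathrm{ev}(g)=\sum_\lambda f^\lambda s_\lambda$, Lemma 4.3 gives
$$\sum_\lambda f^\lambda\,\xi_{\emptyset\nu}(1,S_\lambda)\le f^\nu\qquad(t=1).$$
All terms are nonnegative. For $\lambda=\nu$, the array $b=\sum_{j\ge0}\sigma^jm_\nu$ contributes $1$. Consequently, it is the only contribution to any of the $\xi_{\emptyset\nu}(1,S_\lambda)$. By positivity, this remains true for general $t$, and also for $\xi_{\emptyset\nu}(S_\lambda,1)$.

For this array, (4.1) gives
$$\Lambda(\sigma b,m_\nu)=\beta(m_\nu,b-\sigma b)=e(\nu).$$
Hence
$$\xi_{\emptyset\nu}(1,S_\lambda)=\delta_{\lambda\nu}\,t^{e(\nu)},\qquad
\xi_{\emptyset\nu}(S_\lambda,1)=\delta_{\lambda\nu}\,t^{-e(\nu)}.$$
By Lemma 4.3, the first equality proves the theorem for $\mu=\emptyset$.

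For general $\mu$, the twisted trace property allows us to replace $g$ by $\sigma^Lg$. Applying (5.2) twice, we obtain
$$\xi_{\emptyset\nu}(S_\mu,g)=t^{-e(\mu)}\xi_{\mu\nu}(1,g)
=t^{-2e(\mu)}\xi_{\emptyset\nu}(1,S_\mu\,\sigma^Lg).$$
For large $L$, (4.2) gives $\mathrm{ev}(S_\mu\,\sigma^Lg)=t^{e(\mu)}s_\mu\,\mathrm{ev}(g)$. This completes the proof. ∎

## 6. Specialization at roots of unity

Let $d\ge1$. Choose $\zeta$ such that $\zeta^d=-1$ and $\zeta^2$ is a primitive $d$-th root of unity. Define
$$F\Big(\sum_pc_p(t)X^p\Big)=\sum_pc_p\big((-1)^d\big)\,X^{dp}.$$
The next lemma is a form of the quantum Frobenius property of theta functions [Ma]. We include the calculation because the signs will matter.

**Lemma 6.1.** *For every $p$ and every generic $\theta$,*
$$\vartheta_{dp}^\theta\big|_{t=\zeta}=F(\vartheta_p^\theta).$$

*Proof.* In (3.1), replace $h$ by $dh$ and set $t=\zeta$. Then $[dh]_{t^r}=0$ unless $r=dr'$. For $r=dr'$, the term in the exponential is
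$$\frac h{r'}\,(-1)^{dr'-1+r'(dh-1)}\;w\big((-1)^{dr'+r'-1}\big)\,u^{dr'}.$$
This is the $r'$-th term of (3.1) at $t=(-1)^d$, with $u$ replaced by $u^d$. Therefore $F$ commutes with crossing a wall.

Since $\theta_{dp'}=d\,\theta_{p'}$, the family $F(\vartheta_p^\theta)$ satisfies the defining property of $\vartheta_{dp}$. ∎

In particular, at $t=\zeta$ we have $\vartheta_{dm_\lambda}=\sum_TX^{dm_T}$. By (4.2), for any $g\in\mathcal A$,
$$\mathrm{ev}(g\,\vartheta_{dm_\lambda})=(-1)^{d\,e(\lambda)}\ \mathrm{ev}(g)\,(p_d\circ s_\lambda)
\qquad(t=\zeta). \tag{6.1}$$

## 7. The rule

We return to the data of Section 2. For each $b\in B_{\emptyset\nu}$, fix a generic point $\theta$ near $\theta_b$. A *state* $D$ consists of:

- an array $b\in B_{\emptyset\nu}$;
- a tree $\tau_0$ of $\vartheta_{\sigma b}^\theta$;
- for each $z\in Z$, a tree $\tau_z$ of $S_{\lambda(z)}^\theta$.

Writing $p_z=p(\tau_z)$, we require
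$$p_0+\sum_{z\in Z}p_z=b.$$
We regard $\tau_0$ as placed at the origin of $\mathbb R^3$. The group $\Gamma$ acts on states by moving the other trees. By (3.3), Lemma 5.2 and positivity, only finitely many states have all their values nonzero. We keep only those.

Let $W_z$ be the $SU(2)$-module with character $w(\tau_z)$. For $0\ne v\in\mathbb R^3$, let $H_v\subset\mathbb C^2$ be the line corresponding to $v/|v|\in S^2=\mathbb P^1$. Define
$$E(D)=W_0\otimes\bigotimes_{z\in Z}\Big(W_z\otimes H_z^{-e(\lambda(z))}\Big)\otimes
\bigotimes_{(y,z)}H_{z-y}^{\max(0,\Lambda(p_y,p_z))}. \tag{7.1}$$
The last product runs over ordered pairs of distinct points of $Z\cup\{0\}$.

A lift $\tilde g\in SU(2)$ of $g\in\Gamma$ maps $E(D)$ to $E(gD)$. It acts on each factor and permutes the factors. We use the Koszul sign rule in the middle product, with parity given by $-1\in SU(2)$, and ordinary permutation in the last product. This defines a representation of the preimage of $\Gamma$ on $\bigoplus_DE(D)$.

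**Theorem 7.1.** *This representation factors through $\Gamma$, and*
$$M_\nu\cong\bigoplus_DE(D).$$

*Proof.* By (3.3) and Theorem 5.1 at $t=1$, the two sides have the same dimension.

Let $g$ have order $d$. Choose its lift with eigenvalues $\zeta^{\pm1}$, where $\zeta$ is as in Section 6. Then $\tilde g^d=-1$. Name the poles of the axis $+$ and $-$, so that $\tilde g$ acts on $H_\pm$ by $\zeta^{\pm1}$. For $g=1$, we have $\tilde g=-1$, and we choose an axis avoiding $Z$.

A pole outside $Z$ is assigned the empty partition, exponent $0$ and value $1$. Every cycle $O$ of $g$ off the axis has length $d$.

Only states fixed by $g$ contribute to the trace. In such a state, the tree is constant along each cycle $O$. Write its exponent as $p_O$ and its value as $w_O$. Use the notation $w_-,w_0,w_+$ for the values on the axis. We compute the contribution of each kind of factor.

*The middle product.* On a superspace of parity $\varepsilon$, a cycle of length $d$ contributes the Koszul sign $(-1)^{(d-1)\varepsilon}$. The action of $\tilde g^d$ contributes a further $(-1)^\varepsilon$. A cycle $O$ therefore gives
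$$(-1)^{d\,e(\lambda(O))}\,w_O\big((-1)^d\big).$$
The two poles and the origin together give
$$\zeta^{e(\lambda(-))-e(\lambda(+))}\,w_-(\zeta)\,w_0(\zeta)\,w_+(\zeta).$$

*The last product.* Two points $y,z$ of the axis, with $y$ before $z$ in the order $-,0,+$, contribute $\zeta^{\Lambda(p_y,p_z)}$. Every other ordered pair lies in an orbit of length $d$, on which $\tilde g^d$ supplies a sign. Thus a cycle $O$ and a point $y$ of the axis contribute
$$(-1)^{\Lambda(p_y,p_O)}=\zeta^{\Lambda(p_y,\,dp_O)}.$$
Two distinct cycles contribute
$$(-1)^{d\Lambda(p_O,p_{O'})}=\zeta^{\Lambda(dp_O,\,dp_{O'})}.$$
Pairs within a cycle contribute $1$.

The last product consequently gives $\zeta^\kappa$, where
$$X^{p_-}X^{p_0}X^{p_+}\prod_OX^{dp_O}=t^\kappa X^b.$$
Altogether,
$$\mathrm{tr}(\tilde g\mid E(D))=\zeta^{\kappa+e(\lambda(-))-e(\lambda(+))}\,
w_-(\zeta)w_0(\zeta)w_+(\zeta)\prod_O(-1)^{d\,e(\lambda(O))}w_O\big((-1)^d\big). \tag{7.2}$$

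Sum over the fixed states. By (3.3) and Lemma 6.1, the result is
$$\zeta^{e(\lambda(-))-e(\lambda(+))}\prod_O(-1)^{d\,e(\lambda(O))}\ \cdot\
\xi_{\emptyset\nu}\Big(S_{\lambda(-)},\ S_{\lambda(+)}\prod_O\vartheta_{dm_{\lambda(O)}}\Big)\Big|_{t=\zeta}.$$
Apply Theorem 5.1 and (6.1). The prefactors cancel, leaving
$$\Big\langle s_{\lambda(-)}\,s_{\lambda(+)}\prod_Op_d\circ s_{\lambda(O)},\ s_\nu\Big\rangle.$$
This is (2.1).

For $g=1$, it shows that the trace of $-1$ equals the dimension, so $-1$ acts trivially. The two representations of $\Gamma$ therefore have the same character. ∎

*Proof of Theorem 2.1.* Let $\Gamma_D$ be the stabilizer of $D$. By Frobenius reciprocity,
$$\boxed{\ \langle M_\nu,\chi\rangle_\Gamma=\sum_{D\bmod\Gamma}\ \langle E(D),\chi\rangle_{\Gamma_D}\ } \tag{7.3}$$

By (5.3), $b$ is constant on either side of an interval of polynomial length, and its entries are polynomially bounded. Proposition 3.3 then shows that states have polynomial size and can be recognized in polynomial time.

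Each summand of (7.3) is a nonnegative integer. It can be computed in polynomial time by averaging the explicit character (7.2) over at most $|\Gamma|$ elements.

The multiplicity therefore counts the pairs $(D,j)$ in which $D$ is lexicographically least in its orbit and
$$1\le j\le\langle E(D),\chi\rangle_{\Gamma_D}.\qquad∎$$

## 8. The case of the tetrahedron

**Example 8.1.** Take $n=2$, $|Z|=k\ge4$, all $\lambda(z)=(1)$, and $\nu=(k-2,2)$. Write $a_c=a_{1,c}$ and $b-\sigma b=k\,e_{1,0}+\gamma$. Locality and dominance leave two possibilities for $\gamma$. In both, $S_{(1)}^\theta=X^{e_{1,0}}$, and there is a single state.

| $\gamma$ | $W_0$ | $\Lambda(p_0,p_z)$ |
|---|---|---|
| $2a_0$ | $\bigwedge^2U_{k-2}$ | $2$ |
| $a_0+a_1$ | $U_{k-3}$ | $1$ |

Here $U_h$ is the irreducible $SU(2)$-module of dimension $h$. With $H=\bigotimes_{z\in Z}H_z$, Theorem 7.1 gives
$$M_{(k-2,2)}\cong\Big(\bigwedge\nolimits^2U_{k-2}\otimes H^2\Big)\ \oplus\ \big(U_{k-3}\otimes H\big).$$

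For the tetrahedron, this is $H^2\oplus H$. A rotation of order three acts on $H$ by $-\zeta$, a primitive cube root of unity. The two states thus carry the two nontrivial linear characters of $A_4$, and the rule gives $\langle s_{22}\circ s_1,s_{22}\rangle=1$.

This example also shows what is missing in degree four. The irreducible representation of $S_4$ is spread over two states with different arrays $b$, so the reflections of the tetrahedron cannot act on one array at a time. We leave the following question open.

**Problem 8.2.** Find a way of grouping the states of the tetrahedron that accounts for its reflections, and so separates $s_4\circ s_\lambda$ from $s_{1111}\circ s_\lambda$.
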